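# Global finite-energy wave maps into generic and negatively curved targets in three or more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We construct global finite-energy weak wave maps $\mathbb R^{1+n}\to N$ from arbitrary finite-energy data. The result holds for an open dense set of metrics on every closed manifold $N$ of dimension at least two, for all negatively curved closed manifolds, and for every metric on a closed surface of negative Euler characteristic. For these targets we prove an $h$-principle in the energy class, so both uniqueness and weak compactness fail. The method also shows that a weak $H^1$ limit of weakly harmonic maps need not be weakly harmonic.

## 1. Introduction

Let $N\subset\mathbb R^L$ be a closed connected smooth Riemannian manifold of dimension $m\ge2$, isometrically embedded. Let $A$ be its second fundamental form, $\pi$ the nearest-point projection, and $P_q$ the orthogonal projection onto $T_qN$. Write $z=(t,x)$, $\partial=(\partial_t,\nabla)$ and $\Box=\partial^\mu\partial_\mu=-\partial_t^2+\Delta$. A map $u:\mathbb R^{1+n}\to N$ with $\partial u\in L^2_{\rm loc}$ is a *weak wave map* if
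$$\tau(u):=\Box u-A(u)(\partial^\mu u,\partial_\mu u)=0$$
in distributions. *Finite-energy data* are pairs $u_0:\mathbb R^n\to N$, $u_1\in T_{u_0}N$, with $E_0:=\|\nabla u_0\|_2^2+\|u_1\|_2^2<\infty$.

### Previous results

Global finite-energy weak solutions were constructed by Shatah [14] for spheres and by Freire [5] for compact homogeneous spaces; see also Zhou [19]. For $n=2$ and arbitrary $N$, Freire, Müller and Struwe [6] proved weak compactness of wave maps of bounded energy, and Müller and Struwe [9] proved global existence. Geng and Wang [7] recently recovered the results for spheres and $SO(m)$ by De Giorgi's variational method. As they recall, existence for general targets in dimensions $n\ge3$ has remained open. The known proofs in these dimensions use the conservation laws of a transitive isometry group.

Non-uniqueness was known in special symmetric situations; see [18]. Qu and Zhang [12] recently applied convex integration to scalar semilinear wave equations below the energy class.

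### New results

Let $\mathcal R$ be the curvature operator on $\Lambda^2TN$. Let $\mathcal A$ be the smallest vector space of functions that contains $\operatorname{tr}\mathcal R^k$ for all $k\ge1$ and is closed under $(f_1,f_2)\mapsto\langle\nabla f_1,\nabla f_2\rangle$. It contains the scalar curvature. Consider the following conditions.

- **(a)** At some point of $N$, the differentials of the functions in $\mathcal A$ span the cotangent space.
- **(b)** The geodesic flow on the unit tangent bundle has a dense orbit, and some sectional curvature is negative.
- **(c)** $m=2$, and no cover of $N$ of degree at most two has a nonzero Killing field.

On every closed manifold of dimension $m\ge2$, condition (a) holds for a $C^\infty$-open and dense set of metrics (Proposition 12). Condition (b) holds for every negatively curved $N$, since its geodesic flow is ergodic [1]. Condition (c) holds for every metric when the Euler characteristic is negative, since zeros of Killing fields on surfaces have index one.

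**Theorem 1 (existence).** *Let $n\ge3$ and let $N$ satisfy (a), (b) or (c). For all finite-energy data there are infinitely many weak wave maps $u:\mathbb R^{1+n}\to N$ with*
$$\partial u\in C_b(\mathbb R;L^2(\mathbb R^n)),\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1).$$
*If $E_0>0$, infinitely many of them satisfy $\sup_t\|\partial u(t)\|_2^2\le C(N,n)E_0$.*

Write $\|f\|_{\infty,p}=\sup_t\|f(t)\|_{L^p}$, and let
$$\mathcal X=\{u\in C(\mathbb R;L^2_{\rm loc}):\ u\in N\text{ a.e.},\ \partial u\in C_b(\mathbb R;L^2),\ \Box u\in C_b(\mathbb R;L^1)\}.$$
By mollification, the usual chain rule for $\Box$ holds in $\mathcal X$. In particular $\tau(u)=P_u\Box u$.

**Theorem 2 ($h$-principle).** *Under the same assumptions there is $C=C(N,n)$ with the following property. Let $u\in\mathcal X$ and $\eta>0$. Let $\Omega\subset\mathbb R^{1+n}$ be open, and suppose that, for every $t$, $\tau(u)(t)=0$ a.e. outside the slice $\Omega_t$. Then there is a weak wave map $u'\in\mathcal X$ with*
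$$\|u'-u\|_{\infty,2}\le\eta,\qquad \|\partial(u'-u)\|_{\infty,2}^2\le C\|\tau(u)\|_{\infty,1},$$
*such that $(u',\partial u')(t)=(u,\partial u)(t)$ a.e. outside $\Omega_t$, for every $t$.*

Thus every smooth map that is constant outside a compact subset of spacetime is a weak limit of weak wave maps with uniformly bounded energy. Some absence of symmetry is necessary in Theorem 2. Indeed, for a Killing field $X$, the law $\partial^\mu\langle X(u),\partial_\mu u\rangle=0$ passes to weak limits.

Whether weak limits of weakly *harmonic* maps are weakly harmonic is another long-standing question; it is the case $p=2$ of [17, Question A]. The answer is yes in dimension two [2], for homogeneous targets [16], and for sequences of stationary maps (see [8]). Rivière [13] and Ziener [20] constructed singular weakly harmonic maps into $S^2$, a target for which weak compactness holds. In general the answer is no.

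**Theorem 3.** *There are real-analytic metrics on $S^2\times S^2$, arbitrarily close to the round product, with the following property for all $n\ge3$. Every smooth map $\mathbb R^n\to S^2\times S^2$ that is constant outside a ball is a weak $H^1_{\rm loc}$ limit of weakly harmonic maps equal to that constant outside the ball.*

Theorem 1 does not cover every compact target. For example, surfaces of revolution remain untreated. We also do not claim the energy inequality with constant one. For smooth data that inequality forces agreement with the classical solution while it exists [15], and our construction does not respect this.

### Method

We regard $\tau(u)$ as a force. A lattice of tiny bubbles at the capacity scaling of Cioranescu and Murat [3] cancels a given force and leaves a new force in the bubble cores. We define a function $c$ on $TN$ that measures the least force left after repeating this operation. If $c\equiv0$, an iteration in the spirit of convex integration [11, 10, 4] converges in the energy norm (Sections 3 and 4). The function $c$ turns out to be a first integral of the geodesic flow, and curvature forces it to vanish (Sections 5–7).

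## 2. Bubbles and the residual cost

Let $SN$ be the unit tangent bundle, $\Phi_s$ the geodesic flow on $TN$, and $G(y)=1/(4\pi|y|)$ on $\mathbb R^3$. We write $\operatorname{avg}$ for the mean over periodic variables. For a geodesic $\gamma$ of any constant speed,
$$\tau(\gamma\circ\varphi)=(\Box\varphi)\,\gamma'(\varphi).\tag{2.1}$$

A *bubble with charge* $v\in T_pN$ is the endpoint $w=w_1$ of a smooth family $w_s:\mathbb R\times\mathbb R^3\to N$, $0\le s\le1$, with a common period in $t$, such that for some $r_0$,
$$w_0\equiv p,\qquad w_s(t,y)=\exp_p(-sG(y)v)\quad\text{for }|y|\ge r_0.$$
It suffices to have a smooth coefficient $\sigma(s)$ in place of $s$, with $\sigma(0)=0$ and $\sigma(1)=1$, because one can interpolate between the two coefficients on an annulus. By (2.1), $\tau(w_s)=0$ for $|y|\ge r_0$.

Bubbles can be moved. Let $X$ be a smooth vector field with $X(p)=v$. Let $\zeta(y)$ be a cutoff that vanishes near $0$ and equals one for $|y|\ge r_0$. For $q$ near $p$, the family
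$$w_{q,s}=\pi\Big(w_s+(1-\zeta)(q-p)+\zeta\big[\exp_q(-sGX(q))-\exp_p(-sGv)\big]\Big)\tag{2.2}$$
defines a bubble with charge $X(q)$.

A *gauge* is an upper semicontinuous function $\kappa:TN\to[0,\infty)$ that is positively homogeneous of degree one on the fibres. Define
$$\kappa[w]=\operatorname{avg}_t\int_{\mathbb R^3}\kappa(\tau(w))\,dy,\qquad \mathcal T\kappa(v)=\inf\sum_i\kappa[w^i].$$
The infimum is over finite families of bubbles whose charges lie in the fibre of $v$ and sum to $v$. Dilating spacetime by $\lambda$ multiplies both charge and cost by $\lambda$. Hence $\mathcal T\kappa$ is sublinear on each fibre.

Let $\varrho$ be a smooth radial probability density supported near the sphere $\{G=s\}$, where $s>0$. Then $\exp_p(-(G*\varrho)v)$ is a bubble with charge $v$. Shrinking the support and using (2.1) gives
$$\mathcal T\kappa(v)\le\inf\{\kappa[w]:w\text{ has charge }v\}\le\kappa(\Phi_{-s}v).\tag{2.3}$$
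Letting $s\to0$ gives $\mathcal T\kappa\le\kappa$.

If bubbles $w^i$ at $p$ are moved by (2.2), then for $v'\in T_qN$,
$$\mathcal T\kappa(v')\le\sum_i\kappa[w^i_{q,1}]+\kappa\Big(v'-\sum_iX_i(q)\Big).$$
By Fatou's lemma, $\mathcal T\kappa$ is upper semicontinuous. It is therefore a gauge.

Set $c_0(v)=|v|$ and $c_{j+1}=\mathcal Tc_j$. The *residual cost* is the decreasing limit $c=\lim c_j$. It is a gauge and is sublinear on the fibres.

**Lemma 4.** *Every bubble $w$ with charge $v$ satisfies $c(v)\le c[w]$. Moreover, $c$ is Lipschitz on $SN$ and invariant under the geodesic flow.*

*Proof.* The first claim follows from $c_{j+1}(v)\le c_j[w]$ by monotone convergence. With (2.3), it gives $c\circ\Phi_s\le c$ for $s>0$. The flow preserves Liouville measure, so $c\circ\Phi_s=c$ a.e. on $SN$, for each $s$.

Fix $s>0$ smaller than half the injectivity radius, and put $M=\max_{SN}c$. By sublinearity, $c$ is $M$-Lipschitz on each fibre. Let $v_1,v_2\in SN$ be at small distance $d$. There is $v_3$ in the fibre of $v_2$ with
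$$\exp(sv_3)=\exp(sv_1),\qquad |v_3-v_2|+|\Phi_sv_3-\Phi_sv_1|\le Cd.$$
Since $c(\Phi_sv_3)\le c(v_3)$, we obtain
$$c(\Phi_sv_1)\le c(v_2)+CMd.$$
Take $v$ in the dense set where $c(\Phi_{\pm s}v)=c(v)$, and let $v'$ be any nearby unit vector. Apply the inequality to the pairs $(v,v')$ and $(\Phi_{-s}v',\Phi_{-s}v)$. This gives $|c(v)-c(v')|\le CM\operatorname{dist}(v,v')$. By density, $c$ is $CM$-Lipschitz. Invariance then holds everywhere. ∎

## 3. The $h$-principle when $c\equiv0$

Call a gauge *regular* if it is positive and Lipschitz on $SN$. Extend it to $N\times\mathbb R^L$ by $\kappa(q,\xi)=\kappa(P_q\xi)$. Then
$$|\kappa(q,\xi)-\kappa(q',\xi')|\le C(|\xi-\xi'|+|q-q'||\xi|).\tag{3.1}$$
For a function $F(z,q)$ we abbreviate $F(z,u(z))$ to $F(u)$. Unmarked integrals in this section are over $\mathbb R^n$ at fixed time.

**Lemma 5 (inserting one lattice).** *Fix a regular gauge $\kappa$ and a family (2.2), defined for $q$ near the closure of an open set $O$. Put*
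$$k(t,y)=\max_{q\in\overline O}\kappa(\tau(w_{q,1}))(t,y),\qquad \bar k=\operatorname{avg}_t\int_{\mathbb R^3}k\,dy.$$
*There is $C$, depending only on these objects, such that the following holds.*

*Let $u\in\mathcal X$, $\delta>0$ and $\chi\in C_c^\infty(\Omega\times O;[0,1])$. Let $F:\mathbb R^{1+n}\times N\to\mathbb R^L$ be smooth, with compact support over each compact time interval. Then there are maps $u_h\in\mathcal X$, equal to $u$ outside a fixed compact subset of $\Omega$, such that uniformly in $t$, as $h\to0$,*
$$\|u_h-u\|_2+\|\partial(u_h-u)\|_1\to0,\qquad \|\partial(u_h-u)\|_2^2\le C\delta\int\chi(u)+o(1),\tag{3.2}$$
$$\begin{aligned}\int\kappa\big(u_h,\tau(u_h)-F(u_h)\big)\le{}&\int\kappa\big(u,\tau(u)-(F+\delta\chi X)(u)\big)\\&+\delta\int\big(\bar k\chi+C\chi(1-\chi)\big)(u)+o(1).\end{aligned}\tag{3.3}$$

*Proof.* **Construction.** Write $y=(x_1,x_2,x_3)$, and put
$$r=\delta h^3,\qquad d=\operatorname{dist}(y,h\mathbb Z^3),\qquad a=\frac r{r+d},\qquad b=\frac r{(r+d)^2}.$$
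On the unit cube, write the periodic Green function as $G+G_0$. Here $G_0$ is smooth and even, $\Delta G_0=1$, and we normalize $G_0(0)=0$. Let $\zeta$ be a cutoff that vanishes on $B_1$ and equals one outside $B_2$. On $[-h/2,h/2]^3$ set
$$g_h(y)=rG(y)+\delta h^2\zeta(y/h^2)G_0(y/h),$$
and extend periodically. Off the lattice, $g_h$ is smooth and satisfies
$$|g_h|\le Cr/d,\qquad |\nabla g_h|\le Cr/d^2,\qquad |\Delta g_h|\le C\delta.$$
Also $\Delta g_h=\delta$ for $d\ge2h^2$.

For small $h$ define
$$W(z;s,q)=\begin{cases}w_{q,s}\big(t/r+\sqrt h\,j_1,\ (y-hj)/r\big),&|y-hj|\le h^2,\ j\in\mathbb Z^3,\\ \exp_q(-sg_h(y)X(q)),&d\ge r_0r.\end{cases}$$
The two formulas agree on the overlap, and $W(z;0,q)=q$. Set $u_h=W(z;\chi(u),u)$, understood as $u$ where $u\notin O$. This is a smooth function of $(z,u)$, so $u_h\in\mathcal X$.

**The new force.** The $(s,q)$-derivatives of $W-q$ of order at most two are bounded by $Ca$. Those of $\partial_zW$ of order at most one are bounded by $Cb$. In particular $|\partial_zW|\le Csb$. The chain rule gives
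$$\begin{aligned}\partial(u_h-u)&=\partial_zW+O\big(a(1+|\partial u|)\big),\\ \Box(u_h-u)&=\Box_zW+O\big(b(1+|\partial u|)+a(1+|\partial u|^2+|\Box u|)\big).\end{aligned}$$

On compact sets, $a\le1$ tends to zero in measure, while $b$ is bounded in $L^2$ and tends to zero in $L^1$. For $t$ in a compact interval, $|\partial u(t)|^2$ and $|\Box u(t)|$ are uniformly integrable. Hence the two remainders tend to zero in $L^2$ and $L^1$ respectively, uniformly in $t$. The first part of (3.2) follows.

Apply $P_{u_h}=P_u+O(a)$ to the second identity, and use (2.1) where $d\ge r_0r$. This gives
$$\tau(u_h)=\tau(u)-\delta(\chi X)(u)+e_h+o(1)\quad\text{in }L^1,\tag{3.4}$$
where $e_h=1_{\{d\le r_0r\}}P_W\Box_zW$ is the force in the cores.

The function $s\mapsto\kappa(\tau(w_{q,s}))-s\kappa(\tau(w_{q,1}))$ is uniformly Lipschitz and vanishes at $s=0$ and $s=1$. Therefore
$$\kappa(u_h,e_h)\le\chi(u)k_h+C\big(\chi(1-\chi)\big)(u)\,b^2,\tag{3.5}$$
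where
$$k_h=r^{-2}\sum_jk\big(t/r+\sqrt h\,j_1,(y-hj)/r\big)\le Cb^2.$$

**Averaging.** For $f\in C_c^\infty(\mathbb R^n)$, Riemann sums give
$$\int fb^2\to\frac{4\pi}3\delta\int f,\qquad \int fk_h\to\delta\bar k\int f.\tag{3.6}$$
The second limit is uniform in $t$. Indeed, the phase $\sqrt h\,j_1$ runs through a full period, in steps of size $\sqrt h$, over a spatial distance $O(\sqrt h)$.

On a lattice cube $Q\subset\mathbb R^3$, the Sobolev–Poincaré inequality gives
$$\int_Q|f-f_Q|b^2\,dy\le C\|\nabla_yf\|_{L^2(Q)}\|b^2\|_{L^{6/5}(Q)}\le C\sqrt{\delta|Q|}\,\|\nabla_yf\|_{L^2(Q)},$$
where $f_Q$ is the mean of $f$ on $Q$. Sum over cubes and integrate in the remaining variables. For functions supported in a fixed compact set, this yields $\int|f|b^2\le C'\|f\|_{H^1}$, with $C'$ independent of $h$.

Thus (3.6) holds uniformly on compact subsets of $H^1$ with common compact support. In particular it applies, uniformly in $t$, to $\chi(u)$ and $(\chi(1-\chi))(u)$.

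The second part of (3.2) now follows from $|\partial_zW|^2\le C\chi(u)b^2$. For (3.3), use (3.1) and (3.4) outside the cores. The cores have locally vanishing measure, so inside them only $e_h$ contributes in the limit. Its contribution is bounded by (3.5) and (3.6). ∎

**Lemma 6 (one stage).** *Let $\kappa,\kappa'$ be regular gauges with $\mathcal T\kappa<\kappa'$ on $SN$. There is $C$ such that, for $u,\Omega,\eta$ as in Theorem 2, some $u'\in\mathcal X$ equals $u$ outside a closed subset of $\mathbb R^{1+n}$ contained in $\Omega$ and satisfies, at every time,*
$$\|u'-u\|_2\le\eta,\qquad \|\partial(u'-u)\|_2^2\le C\|\tau(u)\|_1+\eta,\qquad \int\kappa(\tau(u'))\le\int\kappa'(\tau(u))+\eta.$$

*Proof.* We first find finitely many families (2.2), with associated $(O_i,X_i,\bar k_i)$, and continuous gauges $a_i$ supported over compact subsets of $O_i$, such that
$$v=\sum_ia_i(v)X_i(q),\qquad \sum_ia_i(v)\bar k_i\le\kappa'(v)\qquad(v\in T_qN).\tag{3.7}$$
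Given $v_0\in SN$, choose bubbles whose charges sum to $v_0$ and whose total cost is less than $\kappa'(v_0)$. If the sets $O_i$ are small, the sum of their $\bar k_i$ is also less than $\kappa'(v_0)$. Give these bubbles coefficient one. For $v$ near $v_0$, absorb the small remainder using bubbles with charges $\pm e_1,\dots,\pm e_m$, where $(e_i)$ is a local frame. A partition of unity on $SN$ and homogeneity give (3.7).

Next choose a smooth $f$ with $\|f-\tau(u)\|_{\infty,1}\le\eta$, whose support lies in $\Omega$ and is compact over compact time intervals. To do so, approximate $\tau(u)(t)$ in $C_c^\infty(\Omega_t)$ at each time, and use continuity and a partition of unity in $t$.

Split each $a_i(P_qf(z))$ by a locally finite partition of unity in $t$ into compactly supported pieces. Approximate each piece uniformly by a smooth $\tilde a\ge0$ supported in a fixed compact subset of $\Omega\times O_i$. Let $\chi_*$ be a smooth nondecreasing function, equal to zero on $(-\infty,0]$ and to one on $[1,\infty)$. Put $\chi_l=\chi_*(\tilde a/\delta-l)$ for $l\ge0$. Finitely many of these functions are nonzero, and
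$$\Big|\tilde a-\delta\sum_l\chi_l\Big|\le\delta,\qquad \delta\sum_l\chi_l(1-\chi_l)\le\delta.$$
Choose $\tilde a$ and $\delta$ separately for each piece. We can then make the sum of all these errors, maximized in $q$ and integrated in $x$, at most $\eta$.

Enumerate the resulting objects as $(\delta_j,\chi_j,X_j,\bar k_j)$, $j\ge1$. This list is locally finite in time. With $C$ the largest of the finitely many constants from Lemma 5, put
$$F_j=\sum_{l>j}\delta_l\chi_lX_l,\qquad M_j=C\sum_{l>j}\delta_l\chi_l,\qquad K_j=\sum_{l>j}\delta_l\big(\bar k_l\chi_l+C\chi_l(1-\chi_l)\big).$$
Start with $u^0=u$, and obtain $u^j$ from $u^{j-1}$ by Lemma 5 with $\delta_j$, $\chi_j$ and $F=F_j$. Consider the three quantities
$$\|u^j-u\|_2,\qquad \|\partial(u^j-u)\|_2^2+\int M_j(u^j),\qquad \int\Big[\kappa\big(u^j,\tau(u^j)-F_j(u^j)\big)+K_j(u^j)\Big].$$
For $h$ small enough, each increases by at most $2^{-j}\eta$ at step $j$. In the second quantity the cross term tends to zero. Indeed, the new increment is bounded in $L^2$ and tends to zero in $L^1$, while $\partial(u^{j-1}-u)(t)$ ranges over a compact subset of $L^2$ on the relevant time interval.

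By (3.7), the initial values of the three quantities are at most
$$0,\qquad C\|\tau(u)\|_1+C\eta,\qquad \int\kappa'(\tau(u))+C\eta.$$
On each compact time interval, $u^j$ eventually stabilizes and $F_j,M_j,K_j$ eventually vanish. After rescaling $\eta$, the limit $u'$ has the required properties. ∎

**Proof of Theorem 2 when $c\equiv0$.** By Dini's argument for upper semicontinuous functions, $c_J<\frac14$ on $SN$ for some $J$. Put $\kappa_J(v)=|v|/4$.

Suppose a regular gauge $\kappa_{j+1}>c_{j+1}$ has been chosen; strict inequalities refer to $SN$. Take regular gauges $\kappa^{(i)}>c_j$ decreasing to $c_j$. By monotone convergence, $\mathcal T\kappa^{(i)}$ decreases to $c_{j+1}$. Dini's argument gives an $i$ with $\mathcal T\kappa^{(i)}<\kappa_{j+1}$. Call this gauge $\kappa_j$. The process ends with $\kappa_0>|\cdot|$.

Suppose $\tau(u)\ne0$. Apply Lemma 6 successively to the pairs $(\kappa_{J-1},\kappa_J),\dots,(\kappa_0,\kappa_1)$, with small tolerances. We obtain a map $u^*$, as close to $u$ as we wish in $\|\cdot\|_{\infty,2}$, with
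$$\|\tau(u^*)\|_{\infty,1}\le\tfrac12\|\tau(u)\|_{\infty,1},\qquad \|\partial(u^*-u)\|_{\infty,2}^2\le C\|\tau(u)\|_{\infty,1}.$$
The constant $C$ is independent of $u$, and $u^*$ again satisfies the hypothesis on $\Omega$.

Iterate with summable tolerances. The increments and their first derivatives are summable in $C_b(\mathbb R;L^2)$, and the forces tend to zero in $C_b(\mathbb R;L^1)$. The quadratic term therefore converges in $L^1_{\rm loc}$, and the limit is the required weak wave map. ∎

## 4. Arbitrary finite-energy data

**Lemma 7.** *For any closed target and any finite-energy data, there is $u\in\mathcal X$ attaining the data, with*
$$\tau(u)(0)=0,\qquad \|\partial u\|_{\infty,2}^2+\|\tau(u)\|_{\infty,1}\le CE_0.$$

*Proof.* We first claim that, for scalar $f\in C_c^\infty(\mathbb R^n)$ and $\eta>0$, there is a smooth $v\in\dot H^1$ with $\Delta v\in C_c^\infty$ and
$$|v-f|\le\eta,\qquad \|\nabla v\|_2\le\|\nabla f\|_2,\qquad \|\Delta v\|_1\le\eta^{-1}\|\nabla f\|_2^2.\tag{4.1}$$

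Choose a smooth even convex function $V$ that vanishes on $[-\eta/2,\eta/2]$, has bounded second derivative, and satisfies $V'(\eta)>\|\Delta f\|_\infty$. Let $v$ minimize $\int\frac12|\nabla v|^2+V(v-f)$ on $\dot H^1\subset L^{2n/(n-2)}$. Comparison with $f$ gives the gradient bound.

The Euler–Lagrange equation is $\Delta v=V'(v-f)$. Testing the resulting equation for $v-f$ with $(\pm(v-f)-\eta)_+$ gives $|v-f|\le\eta$. By elliptic regularity, $v$ is smooth with bounded gradient. Hence $v\to0$ at infinity, and $\Delta v$ has compact support. Finally,
$$\frac\eta2\|\Delta v\|_1\le\int(v-f)\Delta v=\int\nabla v\cdot\nabla(f-v)\le\frac14\|\nabla f\|_2^2.$$
This proves (4.1).

We may assume $E_0>0$. Fix $\rho>0$ such that $\pi$ is smooth on the $6\rho$-neighbourhood of $N$. Since $n\ge3$, we can write
$$u_0=p_\infty+\sum_{j\ge1}f_j,\qquad f_j\in C_c^\infty,\qquad \|\nabla f_j\|_2\le C4^{-j}\sqrt{E_0},$$
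with $p_\infty$ constant. Applying (4.1) to each component gives $v_j$ with $|v_j-f_j|\le2^{-j}\rho$ and $\sum\|\Delta v_j\|_1\le CE_0$.

Let $\zeta\in C_c^\infty(\mathbb R)$ equal one near zero, and set
$$v(t,x)=p_\infty+\sum_j\Big(v_j+\tfrac12t^2\zeta(t/t_j)\Delta v_j\Big).$$
The second derivative of $t^2\zeta(t/t_j)$ is bounded independently of $t_j$. For sufficiently small $t_j>0$ we therefore have $\partial v\in C_bL^2$, $\Box v\in C_bL^1$, and
$$|v(t,x)-u_0(x)|\le2\rho,\qquad \|\partial v\|_{\infty,2}^2+\|\Box v\|_{\infty,1}\le CE_0.$$
Also $\partial_tv(0)=0$ and $\Box v(0)=0$.

Let $\phi$ be the $\mathbb R^L$-valued free wave with data $(u_0-v(0),u_1)$. Note that $|\phi(0)|\le\rho$. Choose $T\in C_c^\infty(\mathbb R^L;\mathbb R^L)$ with $|T|\le3\rho$ and $T(\xi)=\xi$ for $|\xi|\le2\rho$. Put
$$U=v+T(\phi),\qquad u=\pi(U).$$
Then $u$ attains the data, and
$$\Box u=D\pi(U)\big[\Box v+D^2T(\phi)(\partial^\mu\phi,\partial_\mu\phi)\big]+D^2\pi(U)(\partial^\mu U,\partial_\mu U).$$
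This gives $u\in\mathcal X$ and the stated bounds. At $t=0$ the bracket vanishes and $\partial U$ is tangent to $N$. On tangent vectors $D^2\pi=A$, so $\tau(u)(0)=0$. ∎

**Proof of Theorem 1 when $c\equiv0$.** Apply Theorem 2 to the map $u$ of Lemma 7, with $\Omega=\{t\ne0\}$. This gives one solution.

Now choose $\xi\in C_c^\infty(\Omega;\mathbb R^L)$ with $P_u\xi\not\equiv0$. Theorem 2 also applies to $\pi(u+s\xi)$ for all small $s$, with the same energy bound when $E_0>0$. Thus the closure of the solution set, in the distance $\|\cdot\|_{\infty,2}$, contains a nonconstant continuous path. The solution set is therefore infinite. ∎

It remains to prove that each of (a), (b), (c) implies $c\equiv0$.

## 5. A comparison principle

By Lemma 4, $c(\gamma')$ is constant along each geodesic $\gamma$.

**Lemma 8.** *Let $\varphi$ be smooth and subharmonic on $\mathbb R^3$. Let $w:\mathbb R^{1+3}\to N$ be obtained from the static map $\gamma\circ\varphi$ by a compactly supported smooth homotopy. Then*
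$$\iint\big[c(\tau(w))-c(\gamma')\Delta\varphi\big]\,dy\,dt\ge0.$$

*Proof.* Suppose the homotopy is supported in $|y|<r_0$. Let $\zeta$ be a cutoff equal to one on $B_{2r_0}$ and supported in $B_{3r_0}$. Choose a smooth radial $\varphi_0$ that vanishes on $B_{r_0}$, and whose Laplacian is nonnegative, compactly supported, and positive for $2r_0\le|y|\le3r_0$.

For large $M$, the function $\tilde\varphi=\zeta\varphi+M\varphi_0$ is subharmonic. Near infinity it equals $s_0-QG$, where $s_0$ is a constant and $Q=\int\Delta\tilde\varphi$. Apply the given homotopy to $\gamma\circ\tilde\varphi$, repeating it with a large period in time. The result is a bubble with charge $Q\gamma'(s_0)$. By Lemma 4, its cost is at least $c(\gamma')\int\Delta\tilde\varphi$. By (2.1), the contributions outside the support of the homotopy cancel. ∎

Let $Z,Z'$ be constant vector fields on a torus $\mathbb T$, and let $\mathcal P_s$ be parallel transport along $\gamma$ from $0$ to $s$. A *wall* is a map
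$$w(\theta,s)=\exp_{\gamma(\varphi(s))}\big(\mathcal P_{\varphi(s)}\xi(\theta,s)\big),$$
where $\varphi:\mathbb R\to\mathbb R$ is convex and $\xi:\mathbb T\times\mathbb R\to T_{\gamma(0)}N$ is compactly supported. For walls we write $\tau(w)=D_s\partial_sw+D_Z(Z'w)$, where $D$ is the covariant derivative.

**Lemma 9.** *If $\varphi$ and $\xi$ are smooth, then*
$$\operatorname{avg}\int_{\mathbb R}\big[c(\tau(w))-c(\gamma')\varphi''\big]\,ds\ge0.\tag{5.1}$$
*The same holds if they are continuous and piecewise smooth, with finitely many break points in $s$. Each break point then contributes $c([\partial_sw])-c(\gamma')[\varphi']$, where brackets denote jumps.*

*Proof.* Choose a linear map $\Lambda:\mathbb R^2_{t,y_1}\to\mathbb T$ taking $\partial_{y_1}+\partial_t$ to $Z$ and $\partial_{y_1}-\partial_t$ to $Z'$. Substitute $\theta=\theta_0+\Lambda(t,y_1)$ and $s=y_3$. The two meanings of $\tau(w)$ then agree.

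Multiply $\xi$ by a cutoff in $(t,y_1,y_2)$ that equals one on a cube of side $M$ and vanishes at distance one from it. The cutoff region contributes $O(M^2)$ in Lemma 8. Average over $\theta_0$, divide by $M^3$, and let $M\to\infty$.

For the last assertion, mollify $\varphi$ and $\xi$ in $s$ with a nonnegative kernel. The force is affine in $(\varphi'',\partial_s^2\xi)$, with leading coefficients depending smoothly on $(\varphi,\xi)$, and the other terms stay bounded. Continuity and homogeneity of $c$ give the stated limit. ∎

## 6. Curvature gradients have zero cost

Put
$$H_p=\{v\in T_pN:c(v)=c(-v)=0\}.$$
Each $H_p$ is a linear subspace. Their union $H$ is closed and invariant under the geodesic flow.

**Proposition 10.** *For every $k\ge1$, the gradient of $\operatorname{tr}\mathcal R^k$ takes values in $H$.*

*Proof.* Every nonempty open set contains a nonempty open set $O$ on which the eigenvalues of $\mathcal R$, unit eigenvectors, and their normal forms as skew matrices can be chosen smoothly. Indeed, it suffices to shrink until all the relevant multiplicities are constant. Since $H$ is closed, it is enough to prove $\nabla\lambda\in H$ on $O$ when
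$$\mathcal RS=\lambda S,\qquad |S|=1,\qquad S=\sum_{j=1}^J\sigma_j\,e_{2j-1}\wedge e_{2j},$$
with smooth $\sigma_j>0$ and smooth orthonormal fields $e_i$. Define $\hat S$ by $\langle\hat Sa,b\rangle=\langle S,a\wedge b\rangle$.

**Step 1: two interacting waves.** Fix $q\in O$. On the torus $\mathbb T^J_\theta\times\mathbb T^J_\vartheta$ set
$$\alpha=\sum_j\sqrt{\sigma_j/j}\,\big(e_{2j-1}\cos\theta_j+e_{2j}\sin\theta_j\big).$$
Define $\beta$ in the same way using $\vartheta$, and put $\psi=\alpha+\beta$. Let
$$Z_0=\sum_j j\,\partial_{\theta_j},\qquad Z_0'=\sum_j j\,\partial_{\vartheta_j},\qquad \dot\alpha=Z_0\alpha,\qquad \dot\beta=Z_0'\beta.$$
Then
$$\operatorname{avg}(\alpha\otimes\dot\alpha)=\operatorname{avg}(\beta\otimes\dot\beta)=\tfrac12\sum_j\sigma_j(e_{2j-1}\otimes e_{2j}-e_{2j}\otimes e_{2j-1}).\tag{6.1}$$
For either choice of sign, take
$$Z=\varepsilon^{-1}Z_0+\frac{\varepsilon\lambda}2\sum_j\sigma_j\partial_{\vartheta_j},\qquad Z'=\pm\Big(\varepsilon^{-1}Z_0'+\frac{\varepsilon\lambda}2\sum_j\sigma_j\partial_{\theta_j}\Big).$$

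Our convention is $R(a,b,a',b')=\langle\mathcal R(a\wedge b),a'\wedge b'\rangle$, with $\mathcal R$ the identity on the unit sphere. In normal coordinates at $q$,
$$g_x(a,b)=\langle a,b\rangle-\tfrac13R(a,x,b,x)-\tfrac16(\nabla_xR)(a,x,b,x)+O(|x|^4).$$
Write the Christoffel symbols as $\Gamma_1(x)+\Gamma_2(x)+O(|x|^3)$, with $\Gamma_i$ homogeneous of degree $i$. In particular,
$$\langle\Gamma_1(x)(a,b),\nu\rangle=\tfrac13\big[R(a,x,b,\nu)+R(b,x,a,\nu)\big].$$
For a smooth function $\Xi$ on the torus, the map $x=\varepsilon\psi+\varepsilon^3\Xi$ satisfies
$$\pm D_Z(Z'x)=\varepsilon\Big[Z_0Z_0'\Xi+\frac\lambda2\hat S(\dot\alpha+\dot\beta)+\Gamma_1(\psi)(\dot\alpha,\dot\beta)\Big]+\varepsilon^2F+O(\varepsilon^3),\tag{6.2}$$
where $F=\Gamma_2(\psi)(\dot\alpha,\dot\beta)$.

By (6.1) and the first Bianchi identity,
$$\operatorname{avg}_\theta\Gamma_1(\alpha)(\dot\alpha,\dot\beta)=\tfrac13\big(-1-\tfrac12\big)\lambda\hat S\dot\beta=-\tfrac\lambda2\hat S\dot\beta.$$
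Every other Fourier mode of $\Gamma_1(\alpha)(\dot\alpha,\dot\beta)$ has nonzero frequency for both $Z_0$ and $Z_0'$, because the integers $j$ are distinct and positive. The same statements hold with $\alpha$ and $\beta$ exchanged.

We can therefore choose a trigonometric polynomial $\Xi$, smooth in $q$, for which the bracket in (6.2) vanishes. Like $\psi$, it changes sign when all phases are shifted by $\pi$.

**Step 2: the mean force.** Let $g^{(3)}$ be the cubic part of the metric. Then
$$2\langle F,\nu\rangle=Z_0\big[g^{(3)}_\psi(\dot\beta,\nu)\big]+Z_0'\big[g^{(3)}_\psi(\dot\alpha,\nu)\big]-(\partial_\nu g^{(3)})_\psi(\dot\alpha,\dot\beta).$$
The first two terms have mean zero. In the last term, only products containing one $\alpha$ and one $\beta$, in addition to $\dot\alpha$ and $\dot\beta$, have nonzero mean.

Put $\lambda_\nu=\langle(\nabla_\nu\mathcal R)S,S\rangle=\partial_\nu\lambda$. Equation (6.1) and the two Bianchi identities give
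$$\begin{aligned}\operatorname{avg}(\nabla_\nu R)(\dot\alpha,\alpha,\dot\beta,\beta)&=\lambda_\nu,&\operatorname{avg}(\nabla_\nu R)(\dot\alpha,\beta,\dot\beta,\alpha)&=\tfrac12\lambda_\nu,\\ \operatorname{avg}(\nabla_\beta R)(\dot\alpha,\alpha,\dot\beta,\nu)&=\tfrac12\lambda_\nu,&\operatorname{avg}(\nabla_\alpha R)(\dot\alpha,\beta,\dot\beta,\nu)&=\tfrac14\lambda_\nu.\end{aligned}$$
The terms in the second row occur again with $\alpha$ and $\beta$ exchanged. The six terms sum to $3\lambda_\nu$, and each has coefficient $1/12$ in $\langle F,\nu\rangle$. Thus
$$\operatorname{avg}F=\tfrac14\nabla\lambda.\tag{6.3}$$

**Step 3: a thick wall.** For $v\in T_qN$, let $\gamma(s)=\exp_q(sv)$. Fix $\ell>1$. Let $\varphi$ be the even $C^1$ function with $\varphi(0)=0$ and
$$\varphi''=\varepsilon^2\quad\text{for }|s|<\ell,\qquad \varphi''=1\quad\text{for }|s|>\ell.$$
Take $\xi=\zeta(|s|-\ell)(\varepsilon\psi+\varepsilon^3\Xi)$, where the cutoff $\zeta$ equals one on $(-\infty,0]$ and zero on $[1,\infty)$. We apply (5.1) to this wall and integrate in $v$ against a smooth compactly supported probability density $\rho$ on $TN|_O$.

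For $|s|>\ell+1$, the integrand vanishes.

For $|s|<\ell$, both $\varphi$ and $\varphi'$ are $O_\ell(\varepsilon^2)$. Moving the centre of normal coordinates from $q$ to $\gamma(\varphi)$ therefore changes (6.2) by $O_\ell(\varepsilon^3)$. Also $D_s\partial_sw=\varepsilon^2v+O_\ell(\varepsilon^3)$. Hence
$$c(\tau(w))=\varepsilon^2c(v\pm F)+O_\ell(\varepsilon^3).$$

It remains to treat $s=\ell+s'$ with $0<s'<1$, and its mirror image. Here $\varphi=\varphi(\ell)+\varphi'(\ell)s'+s'^2/2$. Regard $\varphi(\ell)$ and $\varphi'(\ell)$ as independent parameters in $[0,1]$. Then $\tau(w)=\Theta_\varepsilon(v)\in TN$ is smooth in $\varepsilon$, $v$, the phases, $s'$ and these two parameters, and it no longer involves $\ell$. The negative powers of $\varepsilon$ cancel as in (6.2), leaving $D_Z(Z'w)=O(\varepsilon)$. In particular, $\Theta_0=\Phi_\varphi$ is a diffeomorphism.

Changing variables by $\Theta_\varepsilon$ shows that
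$$I(\varepsilon)=\operatorname{avg}\int c(\Theta_\varepsilon(v))\,\rho(v)\,dv$$
is smooth near $\varepsilon=0$, uniformly in the parameters. It is even, because replacing $\varepsilon$ by $-\varepsilon$ amounts to shifting all phases by $\pi$. By flow invariance, $I(0)=\int c\rho$. So these two layers contribute at most $C\varepsilon^2$ to (5.1), with $C$ independent of $\ell$.

Altogether,
$$0\le2\ell\varepsilon^2\int\big[\operatorname{avg}c(v\pm F)-c(v)\big]\rho(v)\,dv+C\varepsilon^2+O_\ell(\varepsilon^3).$$
Divide by $\ell\varepsilon^2$, let $\varepsilon\to0$, and then let $\ell\to\infty$. Since $\rho$ is arbitrary,
$$c(v)\le\operatorname{avg}c(v\pm F)\qquad\text{for all }v\in T_qN.$$

Let $v$ be a point of differentiability of $c|_{T_qN}$. Replace $v$ by $Mv$ and let $M\to\infty$. Using both signs, we find that the derivative of $c$ at $v$ in the direction $\operatorname{avg}F$ is zero. This holds for a.e. $v$, so the Lipschitz function $c|_{T_qN}$ is constant in that direction. By (6.3), $c(\pm\nabla\lambda)=c(0)=0$. ∎

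## 7. Vanishing of the residual cost

The next proposition completes the proofs of Theorems 1 and 2.

**Proposition 11.** *Each of (a), (b), (c) implies $c\equiv0$.*

*Proof.* We begin with an observation:
$$H_p=T_pN\text{ on a nonempty open set }O\quad\Longrightarrow\quad c\equiv0.\tag{7.1}$$
Indeed, for every $q$, flow invariance shows that the subspace $H_q$ contains the nonempty open set $\exp_q^{-1}(O)$.

**(a)** Suppose $f$ is smooth and $\nabla f$ takes values in $H$. For small $s$, the map $\Psi_s(p)=\exp_p(s\nabla f)$ is a diffeomorphism. By flow invariance, $Y_s=(\partial_s\Psi_s)\circ\Psi_s^{-1}$ takes values in $H$. So does $\partial_sY_s$, since each $H_p$ is a linear space. The geodesic equation gives
$$\partial_sY_s|_{s=0}=-\nabla_{\nabla f}\nabla f=-\tfrac12\nabla|\nabla f|^2.$$
By polarization and Proposition 10, every function in $\mathcal A$ has its gradient in $H$. Now apply (7.1).

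**(b)** A continuous invariant function is constant if the flow has a dense orbit. Thus $c$ is a multiple of $|\cdot|$. Suppose this multiple is nonzero. Then Lemma 9 holds with $|\cdot|$ in place of $c$.

Choose a unit-speed geodesic $\gamma$ and a parallel unit field $e\perp\gamma'$ that span a plane of curvature $K<0$ at $s=0$. Let $\omega$ be large and put $s_0=\pi/(2\omega)$. On $S^1\times[0,s_0]$, solve the $1+1$ dimensional wave map equation
$$D_sw_s=\omega^2D_\theta w_\theta,\qquad w(\cdot,s_0)=\gamma(s_0),\qquad w_s(\cdot,s_0)=\gamma'+\varepsilon e\cos\theta.$$
For $\varepsilon=0$ the solution is $\gamma(s)$. By the standard local theory, a smooth solution exists for small $\varepsilon$ and depends smoothly on $\varepsilon$.

Extend it by $\gamma(s_0+(1+M)(s-s_0))$ for $s>s_0$, with $M>0$, and then evenly in $s$. This is a wall with $Z=-Z'=\omega\partial_\theta$, and its force is concentrated at $s=0,\pm s_0$. Lemma 9 gives
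$$\operatorname{avg}|w_s(\cdot,0+)|-1+\operatorname{avg}|M\gamma'-\varepsilon e\cos\theta|-M\ge0.$$
Letting $M\to\infty$ shows that $\operatorname{avg}|w_s(\cdot,0+)|^2\ge1$. Energy conservation reads
$$\operatorname{avg}\big(|w_s|^2+\omega^2|w_\theta|^2\big)=1+\varepsilon^2/2.$$
Hence $\omega^2\operatorname{avg}|w_\theta(\cdot,0)|^2\le\varepsilon^2/2$.

The linearization in $\varepsilon$ has the form $J(s)\cos\theta$, so $\omega|J(0)|\le1$. Here
$$J''+\omega^2J+\mathcal KJ=0,\qquad J(s_0)=0,\qquad J'(s_0)=e,$$
where $\mathcal K$ is the Jacobi operator along $\gamma$. By Duhamel's formula, $J=-\omega^{-1}\cos(\omega s)e+O(\omega^{-3})$. Testing the equation with $e\sin\omega s$ gives
$$\omega\langle J(0),e\rangle=-1-\int_0^{s_0}\langle\mathcal KJ,e\rangle\sin\omega s\,ds=-1+\frac K{2\omega^2}+O(\omega^{-3}).$$
For large $\omega$ this is less than $-1$, a contradiction.

**(c)** If the Gauss curvature $K$ is constant, condition (c) forces $K<0$, and (b) applies. Otherwise take a nonempty regular level set of $K$. A shortest geodesic from any point to this set meets it orthogonally. By Proposition 10 and flow invariance, $H_p\ne0$ for every $p$.

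The seminorm $c(v)+c(-v)$ therefore equals $|\langle X_p,v\rangle|$, where $X_p$ is defined and continuous up to sign. Suppose $c\not\equiv0$.

If $X_p=0$, then $X$ is orthogonal to all geodesics from $p$. Two zeros in one small convex ball would give $H_q=T_qN$ on an open set, contrary to (7.1). So the zeros are isolated. Near each zero, $X$ is tangent to the distance circles, and its sign can be chosen continuously. The local choices of sign thus define an unbranched cover of degree at most two, on which $X$ is a continuous vector field.

Along a geodesic, $\langle X,\gamma'\rangle$ is continuous and has constant absolute value. It is therefore constant. For nearby points this gives
$$\langle X_q,\exp_q^{-1}p\rangle=-\langle X_p,\exp_p^{-1}q\rangle.$$
Using two points $p$ in independent directions shows that $X$ is smooth. Hence $X$ is a nonzero Killing field, contrary to (c). ∎

**Proposition 12.** *On any closed manifold of dimension $m\ge2$, the metrics satisfying (a) are $C^\infty$-open and dense.*

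*Proof.* Condition (a) is the nonvanishing of some determinant that depends continuously on finitely many derivatives of the metric. It is therefore open.

For density, fix $p$ and put $f_0=\mathrm{Scal}$ and $f_{i+1}=\langle\nabla f_0,\nabla f_i\rangle$. Suppose $0\le j<m$ and $df_0,\dots,df_{j-1}$ are independent at $p$. Multiply the metric by $e^{2\sigma}$, where near $p$ the function $\sigma$ is a small homogeneous polynomial of degree $j+3$ in normal coordinates. Then $f_0$ changes by
$$Q+O(|x|^{j+2}),\qquad Q=-2(m-1)\Delta_{\mathbb R^m}\sigma.$$
Every small homogeneous polynomial $Q$ of degree $j+1$ arises in this way.

For $j=0$, this lets us arrange $Y=\nabla f_0(p)\ne0$. For $j\ge1$, induction on $i$ shows that $f_i$ changes by $2\partial_Y^iQ+O(|x|^{j+2-i})$ for $1\le i\le j$. Take $Q=\langle Y,x\rangle^j\langle\nu,x\rangle$, with $\nu$ orthogonal to $\nabla f_0(p),\dots,\nabla f_{j-1}(p)$. These gradients are unchanged, while $\nabla f_j(p)$ changes by $2\,j!\,|Y|^{2j}\nu$.

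So an arbitrarily small perturbation makes $df_0,\dots,df_j$ independent at $p$. After $m$ steps, (a) holds. ∎

## 8. Proof of Theorem 3

Sections 2 and 3 and Lemma 8 remain valid, with the same proofs, when the time variable is deleted. Bubbles are then static, $\Box$ becomes $\Delta$, and the phase shifts in Lemma 5 are unnecessary. It therefore suffices to find a target whose static residual cost vanishes.

We will use the two-dimensional form of Lemma 8. If $\varphi$ is smooth and subharmonic on $\mathbb R^2$, and $w$ is obtained from $\gamma\circ\varphi$ by a compactly supported smooth homotopy, then
$$\int_{\mathbb R^2}\big[c(\tau(w))-c(\gamma')\Delta\varphi\big]\ge0.\tag{8.1}$$
To see this, extend $w$ over a long interval in $y_3$, undo the homotopy at both ends, and divide by the length.

On the round $S^2\subset\mathbb R^3$, let $f(x)=x_1^2+2x_2^2$. Give $S^2\times S^2$ the metric
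$$g_\varepsilon=e^{2\varepsilon f(q_2)}g_{S^2}\oplus e^{2\varepsilon f(q_1)}g_{S^2}.$$
We claim that its static residual cost $c^\varepsilon$ vanishes for all small $\varepsilon>0$.

Suppose this fails along a sequence $\varepsilon\to0$. Rescale $c^\varepsilon$ to have maximum one on the unit tangent bundle; this preserves (8.1). The proof of Lemma 4 gives a uniform Lipschitz bound. A subsequence therefore converges locally uniformly to a nonzero continuous function $c^0$. It is sublinear on the fibres and invariant under the geodesic flow of the round product.

Fix $(q_1,q_2)$. In two fixed disjoint discs inside $B_1\subset\mathbb R^2$, place inverse stereographic projections of opposite orientations, at scale $\varepsilon^2$, each sending infinity to $q_1$. Cut them off to $q_1$ on fixed annuli. This gives a smooth map $w_1:\mathbb R^2\to S^2$ of degree zero, equal to $q_1$ outside $B_1$, with
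$$\|\tau_{S^2}(w_1)\|_1=O(\varepsilon^2),\qquad \int|\nabla w_1|^2\to16\pi,\qquad |\nabla w_1|\le C\varepsilon^{-2}.$$

Let $\phi=\frac1{2\pi}\log|\cdot|*|\nabla w_1|^2$. On $B_3$ we have $|\phi|\le C|\log\varepsilon|$, and integration by parts gives $\int_{B_3}|\nabla\phi|^2\le C|\log\varepsilon|$. On $B_3\setminus B_2$, the function $\phi$ is bounded in $C^2$. Put
$$w_2=\exp_{q_2}\big(\varepsilon\phi\,\nabla f(q_2)\big),\qquad w=(w_1,w_2),$$
using the round exponential map.

For $\{i,j\}=\{1,2\}$, the components of the force for the metric $g_\varepsilon$ are
$$\tau_i=\tau_{S^2}(w_i)+2\varepsilon\nabla(f(w_j))\cdot\nabla w_i-\varepsilon e^{2\varepsilon(f(w_i)-f(w_j))}|\nabla w_j|^2(\nabla f)(w_i).$$
By (2.1) and $\Delta\phi=|\nabla w_1|^2$, the terms of order $\varepsilon$ in $\tau_2$ cancel. Hence
$$\|\tau(w)\|_{L^1(B_3)}=O(\varepsilon^2|\log\varepsilon|).$$

Let $\gamma$ be the $g_\varepsilon$-geodesic from $(q_1,q_2)$ with initial velocity $(0,\nabla f(q_2))$. On $B_3\setminus B_2$, the maps $w$ and $\gamma(\varepsilon\phi)$ differ by $O(\varepsilon^2)$ in $C^2$. Patch them together there. Both components of the resulting difference class in $\pi_2(S^2\times S^2)$ vanish, so (8.1) applies with $\varphi=\varepsilon\phi$. It gives
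$$\varepsilon\,c^\varepsilon(0,\nabla f(q_2))\int|\nabla w_1|^2\le C\varepsilon^2|\log\varepsilon|.$$
Thus $c^0(0,\nabla f(q_2))=0$ at every point.

The three coordinate vectors are nondegenerate critical points of $f$. Near each of them, the directions of $\nabla f$ accumulate at every tangent direction. So $c^0(0,v)=0$ for every $v$ based at one of these points. By flow invariance, the same holds for both tangent directions of every great circle through them. These directions span each tangent plane of $S^2$.

By sublinearity, $c^0(0,v)=0$ for all $v$. By symmetry, $c^0(v,0)=0$ for all $v$. Hence $c^0\equiv0$, a contradiction. ∎

## References

1. D. V. Anosov, *Geodesic flows on closed Riemannian manifolds of negative curvature*, Trudy Mat. Inst. Steklov. 90 (1967).
2. F. Bethuel, *Weak limits of Palais–Smale sequences for a class of critical functionals*, Calc. Var. Partial Differential Equations 1 (1993).
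3. D. Cioranescu, F. Murat, *Un terme étrange venu d'ailleurs*, Collège de France Seminar, vol. II, Pitman, 1982.
4. C. De Lellis, L. Székelyhidi Jr., *The Euler equations as a differential inclusion*, Ann. of Math. 170 (2009).
5. A. Freire, *Global weak solutions of the wave map system to compact homogeneous spaces*, Manuscripta Math. 91 (1996).
6. A. Freire, S. Müller, M. Struwe, *Weak convergence of wave maps from (1+2)-dimensional Minkowski space to Riemannian manifolds*, Invent. Math. 130 (1997).
7. Z. Geng, C. Wang, *On variational approximations for wave maps*, arXiv:2605.17536.
8. F.-H. Lin, *Gradient estimates and blow-up analysis for stationary harmonic maps*, Ann. of Math. 149 (1999).
9. S. Müller, M. Struwe, *Global existence of wave maps in 1+2 dimensions with finite energy data*, Topol. Methods Nonlinear Anal. 7 (1996).
10. S. Müller, V. Šverák, *Convex integration for Lipschitz mappings and counterexamples to regularity*, Ann. of Math. 157 (2003).
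11. J. Nash, *$C^1$ isometric imbeddings*, Ann. of Math. 60 (1954).
12. P. Qu, M. Zhang, *Sharp non-uniqueness of weak solutions to the semilinear wave equation*, arXiv:2609.15442.
13. T. Rivière, *Everywhere discontinuous harmonic maps into spheres*, Acta Math. 175 (1995).
14. J. Shatah, *Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model*, Comm. Pure Appl. Math. 41 (1988).
15. M. Struwe, *Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality*, Comm. Pure Appl. Math. 52 (1999).
16. T. Toro, C. Wang, *Compactness properties of weakly $p$-harmonic maps into homogeneous spaces*, Indiana Univ. Math. J. 44 (1995).
17. C. Wang, *A compactness theorem of $n$-harmonic maps*, Ann. Inst. H. Poincaré Anal. Non Linéaire 22 (2005).
18. K. Widmayer, *Non-uniqueness of weak solutions to the wave map problem*, arXiv:1310.4419.
19. Y. Zhou, *Global weak solutions for 1+2 dimensional wave maps into homogeneous spaces*, Ann. Inst. H. Poincaré Anal. Non Linéaire 16 (1999).
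20. D. Ziener, *Nonconstant weakly harmonic maps with constant trace*, arXiv:2609.14760.
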